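# Supersingular K3 surfaces of Artin invariant at most nine are unirational

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A K3 surface $X/k$ is *supersingular* if $N=\mathrm{NS}(X)$ has rank 22. In that case
$$N^\vee/N\cong(\mathbb Z/p)^{2\sigma},\qquad 1\le\sigma\le10,$$
and $\sigma=\sigma(X)$ is the *Artin invariant* [Ar]. The surfaces with invariant $\sigma$ depend on $\sigma-1$ moduli.

Unirational K3 surfaces are supersingular [S1]. The converse is a conjecture of Artin, Rudakov, Shafarevich and Shioda from the 1970s.

**Previous results.** Apart from special examples, the cases known to me are:

* $p=2$, and $p=3$ with $\sigma\le6$ (Rudakov–Shafarevich [RS]);
* $p=5$ with $\sigma\le3$ (Pho–Shimada [PS]);
* $p$ odd with $\sigma\le2$, the Kummer case (Shioda [S2], Ogus [O]).

Liedtke [L] published a proof for all $p\ge5$. It relies on purely inseparable multisections, which Bragg and Lieblich [BL] showed do not exist in general, so the conjecture became open again. This account and the references are from memory.

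**New results.**

**Theorem 1.** *In every positive characteristic, every supersingular K3 surface with $\sigma\le9$ is unirational.*

For $p\ge7$, this enlarges the known range from a one-dimensional family to an eight-dimensional one. It settles the unirationality problem for two classes of surfaces.

**Corollary 2.** *A K3 surface with an elliptic fibration with a section is unirational if and only if it is supersingular.*

**Corollary 3.** *An Enriques surface in odd characteristic is unirational if and only if its K3 cover is supersingular.*

I do **not** prove the remaining case of the conjecture, namely $\sigma=10$ with $p$ odd. This is the generic member of the nine-dimensional supersingular family.

**The idea.** Tayou [T], following Bogomolov–Tschinkel [BT] and Hassett [Ha], constructs rational curves on an elliptic K3 surface $X$ by dividing its Tate–Shafarevich class by a prime $\ell\ne p$. This gives a K3 surface $Y$ with a multiplication map $Y\dashrightarrow X$, along which one pushes rational curves forward. Varying $\ell$ gives countably many curves.

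We apply this construction with $\ell=p$ and Picard rank 22. The zero class can then be divided by $p$ in a *continuous* family of ways. These families go back to Artin [Ar] and also underlie [L] and [BL]. We prove that some smooth rational curve on $Y$ has an image that moves in $X$ as $Y$ varies. No inseparable multisection is needed.

## 2. Standard facts

By [RS] we may assume that **$p$ is odd**. An *elliptic fibration* is a morphism to $\mathbb P^1$ with smooth generic fibre of genus one, possibly without a section. A curve is *horizontal* if it dominates the base. A *$(-2)$-curve* is a smooth rational curve.

Let $S$ be a K3 surface over an algebraically closed field.

**(F1)** We have $H^0(S,\Omega^1)=0$ and $h^1(S,\Omega^1)=20$. The group $\mathrm{Pic}(S)=\mathrm{NS}(S)$ is an even hyperbolic lattice, unchanged by algebraically closed extensions of the ground field. Birational self-maps of $S$ are automorphisms. See [Hu].

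**(F2)** Every class of square $-2$ is an integral combination of $(-2)$-curves. Up to sign, every primitive isotropic class is carried by reflections in $(-2)$-curves to the fibre class of an elliptic or quasi-elliptic fibration. Fibre classes are primitive. A quasi-elliptic K3 surface is unirational. See [RS], [Hu].

**(F3)** An even indefinite lattice splits off a hyperbolic plane $U$ if its rank exceeds the minimal number of generators of its discriminant group by at least 3 [N, Cor. 1.13.5]. By (F2), a supersingular K3 surface with $\sigma\le9$ is therefore quasi-elliptic or has an elliptic fibration with a section.

**(F4)** Consider an elliptic fibration on $S$ with fibre class $F$, generic fibre $C/K$ and Jacobian $E$. There is an exact sequence
$$0\to R\to F^\perp/\mathbb ZF\to E(K)\to0. \tag{1}$$
Here $R$ is an orthogonal sum of irreducible ADE lattices, with one summand of rank $m-1$ for each fibre having $m>1$ components. The group $E(K)$ acts on $S$ by translations. Translation by $P$ adds $dP$ to a divisor class of degree $d$ on $C$.

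If there is a zero section $O$, the height is a quadratic form on $E(K)$, and for $P\neq O$
$$h(P)=4+2(P\cdot O)-\sum_v c_v(P). \tag{2}$$
The sum runs over the reducible fibres, and $0\le c_v\le2/3$ for a fibre with at most three components. See [SS].

**(F5)** If there is a section, the natural map $\mathrm{Br}(S)\to H^1(K,E)$ is injective, with image the Tate–Shafarevich group [G], [Hu, Ch. 11].

## 3. A Brauer class that moves

Put $\kappa=k(u^{1/p^\infty})$, where $u$ is an indeterminate, and let $\bar\kappa$ be an algebraic closure. The following is a form of Artin's description of the Brauer group. We include a proof because the field of definition matters.

**Lemma 4.** *Let $X/k$ be a supersingular K3 surface. Then $\mathrm{Br}(X)[p]\neq0$. Moreover, there is a class $\alpha\in\mathrm{Br}(X_\kappa)[p]$ whose image in $\mathrm{Br}(X_{\bar\kappa})$ has infinite orbit under $\mathrm{Aut}(\bar\kappa/k)$.*

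*Proof.* Let $\lambda\supset k$ be a perfect field. On $X_\lambda$ there are exact sequences of étale sheaves [M, III.4.14]
$$0\to\mathbb G_m\xrightarrow{p}\mathbb G_m\to\nu\to0,\qquad 0\to\nu\to Z^1\xrightarrow{1-\mathsf C}\Omega^1\to0,$$
where $Z^1$ is the sheaf of closed one-forms and $\mathsf C$ is the Cartier operator. Since $H^0(\Omega^1)=0$,
$$H^1(X_\lambda,\nu)=\ker\bigl(1-\mathsf C:H^1(X,Z^1)\otimes_k\lambda\to H^1(X,\Omega^1)\otimes_k\lambda\bigr).$$

In $k$-bases, this kernel is defined by 20 equations of the form $\sum_j a_{ij}x_j=\sum_j b_{ij}x_j^{1/p}$. Their $p$-th powers are additive polynomial equations of degree at most $p$. These define a $k$-subgroup $H\subset\mathbb G_a^n$, and we obtain an exact sequence, functorial in $\lambda$,
$$0\to\mathrm{Pic}(X_\lambda)/p\to H(\lambda)\to\mathrm{Br}(X_\lambda)[p]\to0. \tag{3}$$

Thus $H(k)$ has at least $p^{22}$ elements. By Bézout's inequality, $H$ has at most $p^{20}$ irreducible components. Hence $\dim H>0$, and (3) shows that $\mathrm{Br}(X)[p]$ is infinite.

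The smooth connected unipotent group $H^0_{\rm red}$ contains a copy $\iota:\mathbb G_a\hookrightarrow H$ of the additive group. Let $\alpha$ be the image of $\iota(u)\in H(\kappa)$. The orbit of $\iota(u)$ contains $\iota(u+c)$ for all $c\in k$. The kernel in (3) is finite, so the orbit of $\alpha_{\bar\kappa}$ is infinite. ∎

## 4. Twisting

Let $X/k$ be supersingular, with an elliptic fibration $\pi:X\to\mathbb P^1$ having a zero section $O$. Let $E/k(t)$ be its generic fibre.

**Proposition 5.** *Let $\lambda\supset k$ be perfect, and let $\alpha\in\mathrm{Br}(X_\lambda)[p]$ be nonzero over $\bar\lambda$. There is a K3 surface $Y/\lambda$ with an elliptic fibration $f$ whose generic fibre $C$ is the $E$-torsor defined by $\alpha$. Write $\bar Y=Y_{\bar\lambda}$ and $N=\mathrm{NS}(\bar Y)$, and let $F$ be the fibre class. Then:*

1. *$f$ and $\pi$ have isomorphic geometric fibres.*
2. *There is a dominant map $\eta:Y\dashrightarrow X_\lambda$ over $\mathbb P^1_\lambda$ which, on geometric generic fibres, is multiplication by $p$ up to translation.*
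3. *$F\cdot N=p\mathbb Z$, and $\bar Y$ is supersingular with $\sigma(\bar Y)=\sigma(X)+1$.*
4. *$\mathrm{Gal}(\bar\lambda/\lambda)$ acts trivially on $N$.*

Parts 1–3 are known in substance; compare [L].

*Proof.* **Construction and part 1.** Put $T=\mathbb P^1_\lambda$ and $\mathcal P=R^1\pi_*\mathbb G_m$. Since $R^2\pi_*\mathbb G_m=0$ [G, §3], the class $\alpha$ gives an element of $H^1(T,\mathcal P)$.

Let $\mathcal E^0$ be the identity component of the Néron model. It represents the classes having degree zero on every fibre component [BLR, §9.5]. Taking the total degree and the degrees on the non-identity components gives
$$0\to\mathcal E^0\to\mathcal P\to\mathbb Z\oplus\bigoplus_v i_{v*}\mathbb Z^{m_v-1}\to0,$$
where $m_v$ is the number of components over $v$. The reducible fibres and their components are defined over $k$, so the last sheaf has vanishing $H^1$. Our class therefore lifts to $H^1(T,\mathcal E^0)$.

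Let $C$ be the generic fibre of the resulting torsor, and let $Y\to T$ be its minimal regular projective model. Such models commute with étale base change. Thus $Y$ is étale locally on $T$ isomorphic to $X_\lambda$, with transition maps given by translations by sections of $\mathcal E^0$. This proves part 1. These translations preserve every fibre component, so the components of the reducible fibres of $\bar Y$ are Galois-stable.

Translations also act trivially on $R^1\pi_*\mathcal O=\mathcal O(-2)$, so $R^1f_*\mathcal O_Y=\mathcal O(-2)$. There are no multiple fibres. The canonical bundle formula gives $\omega_Y\cong\mathcal O_Y$, and the Leray sequence gives $H^1(\mathcal O_Y)=0$. Hence $Y$ is a K3 surface.

**Part 2.** Since $p\alpha=0$, we have $\mathrm{Pic}^p_C\cong E$ over $\lambda(t)$. Define $\eta(y)=[py]$.

**Part 3.** Put $K=\bar\lambda(t)$. By (F5), $C_K$ has no rational point, and hence no divisor of degree one. It has a divisor of degree $p$, because $\mathrm{Pic}^p_C(K)\ne\emptyset$ and $\mathrm{Br}(K)=0$. Thus $F\cdot N=p\mathbb Z$.

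Let $W_X$ and $W_Y$ be the lattices $F^\perp/\mathbb ZF$ of the two surfaces over $\bar\lambda$. Their sequences (1) have the same outer terms, so $N$ has rank 22.

Projection orthogonally to $R$ gives two quadratic forms on $E(K)$. We check that they agree. Represent $P\in E(K)$ by $\mathbb Q$-divisors $D_X$ and $D_Y$ orthogonal to all fibre components. Choose a finite separable extension $K'/K$ splitting $C$, and a smooth projective model of $C_{K'}\cong E_{K'}$ with morphisms to both surfaces. Both morphisms have degree $[K':K]$. The pullbacks of $D_X$ and $D_Y$ are orthogonal to all vertical curves, and their difference is numerically vertical. They therefore have the same square, so $D_X^2=D_Y^2$.

It follows from (1) that $W_X$ and $W_Y$ have the same discriminant. Since $\mathrm{NS}(X)\cong U\oplus W_X$ and $F\cdot N=p\mathbb Z$,
$$|\mathrm{disc}\,N|=p^2\,|\mathrm{disc}\,W_Y|=p^{2\sigma(X)+2}.$$

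**Part 4.** Let $V\subset N$ be the span of the fibre components. The filtration $0\subset V\subset F^\perp\subset N$ has graded pieces $V$, $E(K)$ and $p\mathbb Z$. Galois acts trivially on each. For $E(K)$, this holds because it is a subquotient of $\mathrm{NS}(X_{\bar\lambda})=\mathrm{NS}(X)$. The action on the lattice $N$ is thus unipotent. It has finite image, so it is trivial. ∎

## 5. Geometry in Artin invariant ten

**Lemma 6.** *Let $S$ be a supersingular K3 surface with $\sigma=10$ and no quasi-elliptic fibration. Put $N=\mathrm{NS}(S)$. Suppose that $S$ has an elliptic fibration whose fibre class $F$ satisfies $F\cdot N=p\mathbb Z$. Then:*

1. *Every elliptic fibration on $S$ has at most two reducible fibres, each with at most three components. Its fibres are reduced, and its Jacobian has positive Mordell–Weil rank.*
2. *There is a $(-2)$-curve $M$ with $M\cdot F>0$.*
3. *There is an automorphism $g_0$ of $S$ with $g_0^*F\neq F$.*

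*Proof.* The intersection form modulo $p$ has rank $22-20=2$. Its nondegenerate quotient is $Q=N/pN^\vee$.

**Part 1.** The form on the lattice $R$ in (1) has rank at most 2 modulo $p$. Each irreducible summand contributes at least 1 to this rank. A summand of rank at least 3 contains $A_3$, whose determinant is $\pm4$, and would contribute at least 3. So there are at most two summands, each of type $A_1$ or $A_2$. Kodaira's classification shows that all fibres are reduced. By (1), the Mordell–Weil rank is at least 16.

**Two auxiliary classes.** The lattice $F^\perp/\mathbb ZF$ has rank 20 and discriminant $\pm p^{18}$. Its form modulo $p$ therefore has rank at least 2, so $F^\perp$ surjects onto $Q$. Hence the coset $\{x\in N:x\cdot F=p\}$ also surjects onto $Q$.

A nondegenerate binary form over $\mathbb F_p$ takes every value, with $0$ taken at the zero vector. Also $N$ is even, and $(x+aF)^2=x^2+2ap$ on this coset. We can thus find $r,e\in N$ with
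$$r\cdot F=e\cdot F=p,\qquad r^2=-2,\qquad e^2=0.$$

**Part 2.** By (F2), $r$ is a combination of $(-2)$-curves. At least one of them meets $F$.

**Part 3.** The class $e$ is primitive, since $e\cdot F$ generates $F\cdot N$. As $e\cdot F>0$, some product $w$ of reflections in $(-2)$-curves carries $e$ to the fibre class $F'$ of an elliptic fibration.

Each reflection $x\mapsto x+(x\cdot\delta)\delta$ fixes $F$ modulo $pN$. Hence $(w^{-1}F)\cdot F$ is divisible by $p^2$. Since $e\cdot F=p$, we have $F'\ne F$, and so $d=F\cdot F'>0$.

Let $g_0$ be translation by a non-torsion point $P'$ of the Jacobian of this second fibration. On its generic fibre, $g_0^*F-F$ restricts to $-dP'\neq0$. ∎

## 6. Proof of Theorem 1

### Reduction to $\sigma=9$

By (F2) and (F3), we may assume that $X$ has an elliptic fibration with a section. If $\sigma(X)<9$, Lemma 4 and Proposition 5, with $\lambda=k$, give a K3 surface of invariant $\sigma(X)+1$ that dominates $X$. By descending induction, it suffices to treat $\sigma(X)=9$.

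Assume that $\sigma(X)=9$ and that **$X$ is not unirational**. Apply Proposition 5 with $\lambda=\kappa$ to the class $\alpha$ of Lemma 4. We obtain
$$\eta:Y\dashrightarrow X_\kappa,\qquad \sigma(\bar Y)=10.$$
From now on put $K=\bar\kappa(t)$, and regard $C$ and $E$ as curves over $K$.

If $\bar Y$ were unirational, then $X_{\bar\kappa}$ would be. Spreading out a parametrization and specializing would show that $X$ is unirational. So $\bar Y$ has no quasi-elliptic fibration, and Lemma 6 applies to it.

The fibres of $\pi$ are those of $f$. By (2), every nonzero $P\in E(K)$ has $h(P)\ge4-\frac43>0$. Therefore
$$E(K)\text{ is torsion-free of positive rank.} \tag{4}$$

We will show that the fibration $\bar Y\to\mathbb P^1$ descends birationally to $k$, contradicting the choice of $\alpha$.

### Step 1. For every horizontal $(-2)$-curve $M\subset\bar Y$, the curve $\eta(M)$ is defined over $k$

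The curve $M$ is the only effective divisor in its class. By Proposition 5(4), it descends to a smooth curve of genus zero over the perfect field $\kappa$. This field is algebraic over $k(u)$, so the curve is $\mathbb P^1_\kappa$ by Tsen's theorem.

The restriction of $\eta$ gives a nonconstant map $\mathbb P^1_\kappa\to X_\kappa$. It is defined over $k(s)$ for some $s=u^{1/p^n}$, and so gives a rational map over $k$
$$\mathbb A^1_s\times\mathbb P^1\dashrightarrow X.$$
By assumption this map is not dominant. The closure of its image is then an irreducible curve $\Gamma\subset X$, and $\eta(M)=\Gamma_{\bar\kappa}$.

### Step 2. The $(-2)$-curves have many intersection points

We claim that there are infinitely many horizontal $(-2)$-curves, and that each meets the union of the others in an infinite set.

Let $M$ be a horizontal $(-2)$-curve; one exists by Lemma 6. Let $P\in E(K)$ be non-torsion. The translates $M+nP$ are distinct $(-2)$-curves, because their classes on $C$ are distinct.

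The specialization $P(b)$ in the Néron model is torsion for infinitely many $b\in\mathbb P^1(\bar\kappa)$. Suppose otherwise. Then, for every large prime $\ell$, no $P(b)$ has order $\ell$, so $\ell P$ meets $O$ exactly where $P$ does. The multiplicities agree because $[\ell]$ is étale on the Néron model. By (2), $h(\ell P)=\ell^2h(P)$ would be bounded, which is absurd.

For each such $b$ with smooth fibre, choose $n\geq 1$ with $nP(b)=0$. Translation by $nP$ is the identity on $\bar Y_b$. Thus the nonempty set $M\cap\bar Y_b$ lies in $M+nP$. This proves the claim.

### Step 3. The maps $\eta\circ g$ generate the function field

Put $A=\bar\kappa(\bar Y)$ and $B=\eta^*\bar\kappa(X)$, so that $K\subset B\subset A$. Let $\Lambda$ be the compositum of the fields $g^*B$ for $g\in\mathrm{Aut}(\bar Y)$. It is stable under $\mathrm{Aut}(\bar Y)$. We claim that $\Lambda=A$. Take $g_0$ as in Lemma 6.

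*The extension $A/\Lambda$ is separable.* The fibres of $f$ are reduced, so $f^*\Omega^1_{\mathbb P^1}\to\Omega^1_{\bar Y}$ vanishes at only finitely many points. The saturated line subsheaf determined by $dt$ is therefore $\mathcal O(-2F)$. The one determined by $d(g_0^*t)$ is $\mathcal O(-2g_0^*F)$. These sheaves are not isomorphic, so the two differentials are independent over $A$. Both $t$ and $g_0^*t$ lie in $\Lambda$. Hence $\Omega^1_{A/\Lambda}=0$, and the finite extension $A/\Lambda$ is separable.

Multiplication by $p$ has separable degree $1$ or $p$. It remains to exclude $[A:\Lambda]=p$.

*Suppose the degree is $p$.* Let $D/K$ be the regular projective curve with function field $\Lambda$, so that $\eta$ factors as $C\to D\to E$. The curve $D$ is smooth, because $C\to D$ is faithfully flat and $C$ is smooth. It has genus one, since it lies between two curves of genus one.

Thus $C\to D$ is the quotient by a Galois-stable group of translations $G\subset E(K^{\rm sep})$ of order $p$. The field $L=K(G)$ is cyclic over $K$ of degree dividing $p-1$. Since $C\times_DC\cong C\times_KG$, the Galois closure of $A/\Lambda$ is $AL=A\otimes_KL$.

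The automorphism $g_0^*$ preserves $\Lambda\subset A$, so it extends to this Galois closure. It therefore preserves the reduced branch divisor of $AL/A$ on $\bar Y$.

Now $L/K$ is a Kummer extension and all fibres of $f$ are reduced. So this divisor is the sum of the full fibres over the branch points of $L/K$. Its class is $mF$, where $m$ is the number of branch points. Since $g_0^*F\ne F$, we get $m=0$. As $\mathbb P^1_{\bar\kappa}$ is simply connected, $L=K$. Then $E(K)$ contains $G$, contradicting (4).

Hence $\Lambda=A$.

### Step 4. Descent to $k$

By Step 3, there are automorphisms $g_1=1,g_2,\dots,g_n$ such that
$$\Phi=(\eta g_1,\dots,\eta g_n):\bar Y\dashrightarrow X^n_{\bar\kappa}$$
is birational onto the closure $Z$ of its image. We show that $Z\cap X^n(k)$ is Zariski dense in $Z$.

Choose a dense open set $Y^\circ\subset\bar Y$ on which every $\eta g_i$ is defined and quasi-finite, and such that every $g_i(Y^\circ)$ avoids the singular fibres of $f$. If a $(-2)$-curve $M$ meets $Y^\circ$, then each $g_i(M)$ meets a smooth fibre and so is horizontal. By Step 1, the irreducible curves
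$$\Gamma_i(M)=\overline{\eta g_i(M\cap Y^\circ)}$$
are defined over $k$.

Fix such an $M$. By quasi-finiteness, only finitely many $(-2)$-curves $M'$ meeting $Y^\circ$ satisfy $\Gamma_i(M')=\Gamma_i(M)$ for some $i$. For every other $M'$, and every $y\in M\cap M'\cap Y^\circ$, we have
$$\eta g_i(y)\in\Gamma_i(M)\cap\Gamma_i(M')\subset X(k)\qquad(1\le i\le n).$$
The inclusion holds because distinct irreducible curves defined over the algebraically closed field $k$ meet only in $k$-points.

By Step 2, this gives infinitely many $y\in M\cap Y^\circ$ with $\Phi(y)\in X^n(k)$. The same holds for infinitely many curves $M$. So $Z\cap X^n(k)$ is dense in $Z$, and consequently $Z=(Z_0)_{\bar\kappa}$ for a subvariety $Z_0\subset X^n$ defined over $k$.

Under the identification $A=\bar\kappa(Z)$, the function $t$ is $\pi\circ\mathrm{pr}_1$, which is defined over $k$. Every $\tau\in\mathrm{Aut}(\bar\kappa/k)$ therefore extends to an automorphism of $A$ fixing $t$. Thus the conjugate curve ${}^\tau C$ is isomorphic to $C$ over $K$.

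Two $E$-torsors with isomorphic underlying curves have classes in the same orbit of the finite group $\mathrm{Aut}_K(E,O)$. Hence $[C]\in H^1(K,E)$ has finite orbit under $\mathrm{Aut}(\bar\kappa/k)$. By (F5), so does $\alpha_{\bar\kappa}$. This contradicts Lemma 4 and proves Theorem 1. ∎

## 7. The corollaries and the remaining case

*Proof of Corollary 2.* Unirationality implies supersingularity by [S1]. Conversely, let $X$ be supersingular and elliptic with a section. For $p=2$, apply [RS]. For odd $p$, Lemma 4 and Proposition 5 give a supersingular K3 surface of invariant $\sigma(X)+1$. Thus $\sigma(X)\le9$, and Theorem 1 applies. ∎

*Proof of Corollary 3.* Let $X\to S$ be the étale K3 double cover of the Enriques surface $S$. If $S$ is unirational, a smooth projective rational surface maps onto it. That surface is simply connected, so the map lifts to $X$. Hence $X$ is unirational, and so supersingular.

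Conversely, suppose $X$ is supersingular. The lattice $\mathrm{Num}(S)$ is unimodular of rank 10, and pullback multiplies its form by 2. The form on $\mathrm{NS}(X)$ therefore has rank at least 10 modulo $p$. This gives $22-2\sigma\ge10$, so $\sigma\le6$. By Theorem 1, $X$ is unirational, and hence so is $S$. ∎

**The case $\sigma=10$.** Such a surface has no elliptic fibration with a section. For any elliptic fibration on it, its class in the Brauer group of the Jacobian is nonzero, and that group is killed by $p$ [Ar]. The class therefore cannot be divided by $p$ there, and the construction above does not apply.
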